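\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,comma]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\Exp}{\mathrm{E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\zero}{{\mathbf 0}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\stab}{\operatorname{STAB}}

\begin{document}

\title{Zeros Are Enough:\\ A Fully Exponential Rectangle Covering Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We determine, up to the constant in the exponent, how large the
  rectangle covering number of a $d$-dimensional $0/1$-polytope can
  be. The answer is $2^{\Theta(d)}$, and it is attained by the stable
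  set polytopes of explicit graphs of maximum degree three. To our
  knowledge the best previous lower bound, explicit or not, was the
  $2^{\Omega(\sqrt d)}$ that comes from unique disjointness. It
  follows that the face lattice of a $0/1$-polytope can by itself
  force fully exponential extension complexity. The same construction
  gives nonnegative integer matrices of rank at most $d$, with at most
  $2^d$ rows and columns, whose support has nondeterministic
  communication complexity $\Omega(d)$. Its main ingredient is a
  system of local rules that permits at most one `leader', yet can
  still produce one after a small constant fraction of its variables
  has been switched off.
\end{abstract}

\section{Introduction}
How much can one learn about a nonnegative matrix from the positions
of its zeros? The {\em rectangle covering number\/} of the matrix is
the least number of zero-free submatrices needed to cover its nonzero
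entries. For a polytope, one takes the matrix that records how far
each vertex lies from each facet. A $0/1$-polytope in $\reals^d$ has
at most $2^d$ vertices, so $2^d$ rectangles always suffice. We show
that $2^{\Omega(d)}$ rectangles can be necessary. The question can be
approached from several sides:

\paragraph{1. Yannakakis's Rectangles}
The {\em extension complexity\/} of a polytope $P$ is the least number
of facets of a polytope that projects linearly onto $P$.
\cite{Yannakakis91} showed that it is at least the rectangle covering
number. This bound depends only on the face lattice of $P$, and it was
studied systematically from that point of view by \cite{FioriniKPT13}.
It also gave the first superpolynomial lower bounds for the cut,
traveling salesman and stable set polytopes \citep{FioriniMPTW15}. One
would like to know how far it can go.

\paragraph{2. The Square Root}
All superpolynomial covering bounds for $0/1$-polytopes that we know
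of derive from the {\em unique disjointness\/} matrix
\citep{Razborov92,deWolf03,KaibelW15}. That matrix uses about $n^2$
dimensions to obtain a bound of $2^{\Omega(n)}$, so in dimension $d$
it yields $2^{\Omega(\sqrt d)}$. For extension complexity,
\cite{GoosJW18} got past the square root, with a bound of
$2^{\Omega(d/\log d)}$ for stable set polytopes. Their proof relies on
the sizes of the nonzero entries of the matrix that they analyze, and
the support of that matrix has a cover of polynomial size.

\paragraph{3. Why Not Just Count?}
\cite{Rothvoss13} proved by counting that some $0/1$-polytopes have
extension complexity $2^{\Omega(d)}$. His argument encodes a small
extension by a short string. A small cover has no evident short
encoding, since a single rectangle may involve an arbitrary set of
vertices. So even the {\em existence\/} of $0/1$-polytopes with fully
exponential covering number does not follow in this way.

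\paragraph{4. Structural Zeros}
After normalization, a nonnegative matrix is the joint distribution of
two discrete random variables. If that distribution is a mixture of
product distributions, then the supports of the components form a
rectangle cover. Our result thus gives contingency tables of rank at
most $d$, for two variables of at most $d$ bits each, whose structural
zeros alone rule out every latent class model with $2^{o(d)}$ classes.

\subsection{Informal Overview}
We start from a function $F:\{0,1\}^n\to\reals$ with $F(\zero)>0$, of
which we ask three things. It should be {\em nonnegative}, so that it
gives rise to valid inequalities. It should be {\em local}, a sum of
$O(n)$ terms that each involve a bounded number of variables, so that
the resulting polytope has dimension $O(n)$. Finally, its zeros should
be {\em hard to block}: for some fixed $\delta>0$, whichever
$\delta n$ variables an opponent sets to $0$, we can set the others so
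that $F$ vanishes. The first two examples each meet two of these
demands. The third outlines how to meet all three.

\begin{example}{\bf [Unique Disjointness]}\label{ex:udisj}
  Let $F(z)=(1-\sum_i z_i)^2$. Its zeros are the $n$ unit vectors, and
  to block them the opponent has to fix every variable. But $F$
  contains a monomial for every pair of variables. This is unavoidable
  as long as we rely on zeros with disjoint supports. Indeed, let $z$
  and $z'$ be two such zeros, and suppose that no term of $F$ involves
  variables from both supports. Then
  $$F(z+z')=F(z)+F(z')-F(\zero)<0.$$
  Hence a nonnegative local function has only $O(\sqrt n)$ zeros with
  pairwise disjoint supports. We need zeros that overlap and are
  nevertheless hard to block.
\end{example}

\begin{example}{\bf [A Leader on a Path]}\label{ex:path}
  A general way to obtain nonnegative functions is to take
  \begin{equation}\label{eq:recipe}
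    F \;=\; 1-\#\{\text{leaders}\}+K\cdot\#\{\text{broken rules}\},
  \end{equation}
  where $K$ is large and the rules, if obeyed, allow at most one
  leader. For instance, put $z_0=0$, impose the rules
  $z_{i-1}\le z_i$, and call $i$ a leader if $z_{i-1}<z_i$. This $F$
  is local. However, the opponent blocks all its zeros by setting the
  single variable $z_n$ to $0$.
\end{example}

\begin{example}{\bf [Rows that Publish their Names]}\label{ex:grid}
  Arrange the variables in an $N\times N$ grid, and give each row a
  name of $N$ bits, such that any two names differ in half of their
  positions. By placing an expander on each row, we can ensure with
  local rules that a row is either entirely off or at least $85\%$ on.
  In the same way we let each column hold at most one of the two
  values $0$ and $1$. Wherever a row is on, it requires the column
  that crosses it to hold the corresponding bit of its name. Two rows
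  cannot both be on, because they would make opposite demands on some
  column. On the other hand, damage to a small fraction of the grid
  leaves most rows usable. A second, transposed copy of the system
  selects at most one column, and a leader is a cell at which the
  selected row and the selected column are both on.
\end{example}

To turn $F$ into a matrix, we replace each variable by a table of $m$
bits, held by the column player, and a pointer into that table, held
by the row player. For the dimension to remain linear, $m$ has to be a
constant. We show that, even then, every large rectangle realizes all
inputs $z$ that vanish on some small set. Such a rectangle must
contain a zero of $F$.

\paragraph{Overview of the Paper}
Section~\ref{sec:basic} has the definitions and the main theorem.
Section~\ref{sec:leader} makes Example~\ref{ex:grid} precise, and
Section~\ref{sec:lift} passes from functions to matrices and
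polytopes. Section~\ref{sec:conclusion} discusses related work and the
origins of the techniques. The proofs are in the appendix. The only
external result needed for the main theorem, apart from elementary
facts about polytopes, is the existence of explicit expanders.

\section{Basic Definitions and Main Result}\label{sec:basic}
\subsection{Notation for matrices and polytopes}\label{sec:notation}
We write $[n]=\{1,\ldots,n\}$. For $z\in\{0,1\}^n$ and
$e\subseteq[n]$, the restriction of $z$ to $e$ is denoted by $z_e$. We
say that $z$ {\em vanishes on\/} $T$ if $z_i=0$ for all $i\in T$.

\begin{definition}{\bf [Rectangle Covering Number]}
  Let $M$ be a real matrix. A {\em rectangle of $M$\/} is a product
  $A\times B$ of a set of rows and a set of columns such that
  $M(x,y)\neq0$ for all $(x,y)\in A\times B$. We let $\rc(M)$ be the
  least number of rectangles whose union contains all nonzero entries.
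  For a polytope $P$ of positive dimension, $\rc(P)$ is the rectangle
  covering number of its {\em non-incidence matrix}. This matrix has a
  row for each facet and a column for each vertex, and its entry is
  $0$ if the vertex lies on the facet and $1$ otherwise.
\end{definition}

The number $\lceil\log_2\rc(M)\rceil$ is the nondeterministic
communication complexity of deciding whether $M(x,y)\ne0$. It is well
known \citep[see][]{FioriniKPT13} that in lower bounds one may use
arbitrary faces in place of facets:

\begin{proposition}\label{prop:faces}
  Let $M$ be a matrix. Suppose that there are faces $Q_x$ and vertices
  $v_y$ of $P$, indexed by the rows and columns of $M$, such that
  $M(x,y)=0$ if and only if $v_y\in Q_x$. Then $\rc(P)\ge\rc(M)$.
\end{proposition}

For a graph $G$ on $d$ vertices, $\stab(G)\subseteq\reals^d$ is the
convex hull of the indicator vectors of the stable (that is,
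independent) sets of $G$. It is a $0/1$-polytope of dimension $d$.

\subsection{The Main Theorem}
\begin{theorem}\label{thm:main}
  There is a constant $c>0$ such that, for every sufficiently large
  $d$:
  \begin{enumerate}
  \item There is a graph $G_d$ with $d$ vertices and maximum degree at
    most three, constructible in time polynomial in $d$, such that
    $\rc(\stab(G_d))\ge2^{cd}$.
  \item There is a matrix $M_d$ of rank at most $d$, with at most
    $2^d$ rows and columns and with entries in $\{0,1,\ldots,d^2\}$,
    such that $\rc(M_d)\ge2^{cd}$.
  \end{enumerate}
\end{theorem}

Both parts are optimal apart from the value of $c$, since one
rectangle per column gives a cover of size at most $2^d$. The value of
$c$ that our proof provides is extremely small. Because the bound
depends only on the zeros, it survives any change in the nonzero
entries:

\begin{corollary}\label{cor:main}
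  Every polytope that is combinatorially equivalent to $\stab(G_d)$
  has extension complexity at least $2^{cd}$. No probability
  distribution with the same support as $M_d$ is a mixture of fewer
  than $2^{cd}$ product distributions.
\end{corollary}

The first statement follows from Theorem~\ref{thm:main} and
Yannakakis's bound, and the second from the observation on structural
zeros in the introduction.

\section{Local Functions whose Zeros are Hard to Block}\label{sec:leader}
We first formalize the demands made in the informal overview.

\begin{definition}{\bf [Locality, Hitting Number]}\label{def:local}
  A function $F:\{0,1\}^n\to\reals$ is {\em $k$-local\/} if
  \begin{equation}\label{eq:local}
    F(z)=\sum_{e\in\cE}F_e(z_e)
  \end{equation}
  for some functions $F_e$ and some family $\cE$ of nonempty subsets
  of $[n]$, where each member of $\cE$ has at most $k$ elements and
  each $i\in[n]$ lies in at least one and at most $k$ members.

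  If $F(\zero)\ne0$, the {\em hitting number\/} $\hit(F)$ is the least
  size of a set $T\subseteq[n]$ such that $F(z)\ne0$ for every $z$
  that vanishes on $T$.
\end{definition}

The hitting number is $n$ in Example~\ref{ex:udisj} and $1$ in
Example~\ref{ex:path}. Note that the terms $F_e$ may take negative
values. This is essential: if they were all nonnegative, then any $e$
with $F_e(\zero)>0$ could serve as $T$.

\subsection{Solid Sets}
Let $N\ge4$ be a power of $4$. We use the expanders of
\cite{Margulis73} and \cite{GabberG81}, in the form given by
\citet[Construction~8.1 and Theorem~8.2]{HooryLW06}. For every $q$,
this is an explicit undirected $8$-regular multigraph on $q^2$
vertices whose adjacency matrix has norm at most $5\sqrt2$ on the
vectors with sum zero. Take $q=\sqrt N$, and let $W$ be the $25$th
power of the normalized adjacency matrix. Then $W$ is a symmetric
stochastic $N\times N$ matrix with at most $D:=8^{25}$ nonzero entries
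in each row. Write $W(v,U)=\sum_{u\in U}W(v,u)$ and
$W(U,U)=\sum_{v\in U}W(v,U)$. Split the indicator vector of $U$ into a
constant vector and a vector with sum zero. Since
$(5\sqrt2/8)^{25}<1/20$, we get
\begin{equation}\label{eq:mixing}
  W(U,U)\le|U|\left(\frac{|U|}{N}+\frac1{20}\right)
  \qquad\text{for all $U\subseteq[N]$.}
\end{equation}

\begin{definition}
  A set $S\subseteq[N]$ is {\em solid\/} if $W(v,S)\ge9/10$ for all
  $v\in S$. In particular, the empty set is solid.
\end{definition}

\begin{proposition}\label{prop:solid}
  \ \begin{enumerate}
  \item Every nonempty solid set has at least $17N/20$ elements.
  \item For every $B\subseteq[N]$ there is a solid set $S$, disjoint
    from $B$, with $N-|S|\le40|B|$.
  \end{enumerate}
\end{proposition}

\subsection{Selectors and Leaders}
Label the elements of $[N]$ by the binary strings of length
$\log_2N$, and let $\langle i,s\rangle\in\{0,1\}$ be the inner product
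modulo $2$ of the labels of $i$ and $s$. The `name' of row $i$ in
Example~\ref{ex:grid} is the Hadamard codeword
$(\langle i,s\rangle)_{s\in[N]}$. If $i\ne i'$, then
$\langle i,s\rangle\ne\langle i',s\rangle$ for exactly $N/2$ values
of $s$.

\begin{definition}{\bf [Selector]}\label{def:selector}
  A {\em selector\/} is a triple $\sigma=(a,b_0,b_1)$ of $N\times N$
  arrays with entries in $\{0,1\}$. The {\em rules at the cell
    $(i,s)$\/} are:
  \begin{enumerate}
  \item[(R1)] If $a(i,s)=1$, then $\sum_{s'}W(s,s')\,a(i,s')\ge9/10$.
  \item[(R2)] For $u\in\{0,1\}$: if $b_u(i,s)=1$, then
    $\sum_{i'}W(i,i')\,b_u(i',s)\ge9/10$.
  \item[(R3)] $b_0(i,s)$ and $b_1(i,s)$ are not both $1$.
  \item[(R4)] If $a(i,s)=1$, then $b_{\langle i,s\rangle}(i,s)=1$.
  \end{enumerate}
  We let $V(\sigma)$ be the number of cells at which some rule is
  broken, and we call $\sigma$ {\em legal\/} if $V(\sigma)=0$.
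\end{definition}

Taken over all cells, (R1) says that each row of $a$ is the indicator
of a solid set, and (R2) says the same of each column of $b_0$ and of
$b_1$. The all-zero selector is legal. The next proposition shows that
a legal selector picks at most one row, and that a small amount of
damage leaves most choices available.

\begin{proposition}\label{prop:selector}
  \ \begin{enumerate}
  \item If $(a,b_0,b_1)$ is legal, then $a$ has at most one nonzero
    row.
  \item For every set of cells $L\subseteq[N]^2$ there is a set
    $\bar L\subseteq[N]^2$ with $|\bar L|\le1600|L|$ and the following
    property. For each $(i,j)\notin\bar L$ there is a legal selector
    with $a(i,j)=1$ whose three arrays all vanish on $L$.
  \end{enumerate}
\end{proposition}

Now let $n=6N^2$, and read $z\in\{0,1\}^n$ as a pair of selectors
$\sigma=(a,b_0,b_1)$ and $\sigma'=(a',b'_0,b'_1)$. Following
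(\ref{eq:recipe}), we set
\begin{equation}\label{eq:F}
  F_N(z):=1-\sum_{i,j\in[N]}a(i,j)\,a'(j,i)
  +N^2\bigl(V(\sigma)+V(\sigma')\bigr).
\end{equation}

\begin{theorem}\label{thm:function}
  The function $F_N$ is $k$-local for $k=3(D+1)$. It takes values in
  $\{0,1,\ldots,2N^4+1\}$, and it satisfies $F_N(\zero)=1$ and
  $\hit(F_N)\ge N^2/1600$.
\end{theorem}

\section{From Functions to Matrices; from Matrices to Polytopes}
\label{sec:lift}
\subsection{Pointers and Tables}
Fix a positive integer $m$ and let $\Omega=\{0,1\}^m$. For pointers
$x\in[m]^n$ and tables $y\in\Omega^n$, define
$$
y[x]:=(y_1(x_1),\ldots,y_n(x_n))\in\{0,1\}^n,
\qquad M_{F,m}(x,y):=F(y[x]).
$$
This is the usual composition of $F$ with the index gadget
\citep{RazM99}. Let $Y$ be uniform on $\Omega^n$. For a function
$\phi:\Omega^n\to[0,\infty)$ we write
$$
\phi_x(z):=\Exp\bigl[\phi(Y)\mid Y[x]=z\bigr].
$$
We want to deduce from a large value of $\phi_x(\zero)$ that
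$\phi_x(z)$ is positive for many other $z$. To do so we split
$\phi_x(\zero)$ into parts $c_T(x)$, where the part $c_T(x)$ remains a
valid lower bound however the coordinates of $z$ outside $T$ are
changed. On average over $x$, the parts with large $T$ are small.

\begin{proposition}\label{prop:split}
  For every $\phi:\Omega^n\to[0,\infty)$ there are numbers
  $c_T(x)\ge0$, for $T\subseteq[n]$ and $x\in[m]^n$, such that
  \begin{align}
    \sum_{T\subseteq[n]}c_T(x)&=\phi_x(\zero), \label{eq:sum}\\
    c_T(x)&\le\phi_x(z)\quad\text{for every $z$ that vanishes on $T$},
    \label{eq:lower}
  \end{align}
  and such that, for $X$ uniform on $[m]^n$,
  \begin{equation}\label{eq:energy}
    \Exp\sum_{T\subseteq[n]}(m/4)^{|T|}\,c_T(X)^2\le\Exp\bigl[\phi(Y)^2\bigr].
  \end{equation}
\end{proposition}

Applying this to the indicator of the column set of a rectangle gives:

\begin{theorem}\label{thm:lift}
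  Let $F:\{0,1\}^n\to\reals$ satisfy $F(\zero)\ne0$ and
  $\hit(F)\ge h>0$. If $m\ge32n/h$, then $\rc(M_{F,m})\ge2^{h/2}$.
\end{theorem}

For a linear hitting number, then, tables of constant size suffice.

\subsection{Stable Sets}
Theorem~\ref{thm:lift} uses neither nonnegativity nor locality. These
enter in the last step, where nonnegativity turns the zeros in each
row into a face, and locality keeps the dimension linear.

\begin{proposition}\label{prop:polytope}
  Let $F:\{0,1\}^n\to[0,\infty)$ be $k$-local, let $m\ge1$, and put
  $C=2k^34^{mk}$. Then $M_{F,m}$ has rank at most $Cn$. Moreover,
  there is a graph $G$ with at most $Cn$ vertices and maximum degree
  at most three such that $\rc(\stab(G))\ge\rc(M_{F,m})$. For fixed
  $k$ and $m$, the graph can be computed in polynomial time from the
  family $\cE$ in (\ref{eq:local}).
\end{proposition}

Theorem~\ref{thm:main} follows by combining
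Theorems~\ref{thm:function} and~\ref{thm:lift} with
Proposition~\ref{prop:polytope}; see Appendix~\ref{app:main}.

\section{Earlier and Recent Work; Open Problems}\label{sec:conclusion}
\subsection{Bounds that Use More than the Zeros}
Much of the progress on extension complexity since
\cite{FioriniMPTW15} has come from methods that use the numerical
values of the slacks. For the perfect matching polytope this is
necessary: its covering number is polynomial \citep{Yannakakis91},
while its extension complexity is exponential in the number of
vertices of the graph \citep{Rothvoss17}. The lower bounds for linear
relaxations of constraint satisfaction problems
\citep{ChanLRS16,KothariMR22} and for semidefinite relaxations
\citep{LeeRS15} are of this kind as well. So are the recent
exponential bounds for semidefinite formulations of matching
\citep{OpenAI26} and of constraint satisfaction problems
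\citep{KothariL26}; see also the preprint \cite{BoundedInd26}. A lower
bound on the size of a formulation does not imply one on the covering
number, since the inequality between the two runs the other way. What
we claim as new is the bound on the covering number, and with it the
statement about {\em all\/} realizations of a face lattice. We make no
claim of priority for the extension complexity of stable set polytopes
themselves.

\subsection{Origins of the Techniques}
Certifying that there is only one leader by broadcasting its name is
the standard device of {\em proof labeling schemes\/}
\citep{KormanKP10}. There each node stores the whole name, which for
our purposes would cost a logarithmic factor in the dimension. In
Definition~\ref{def:selector} each cell stores only one bit of an
encoded name. Families of sets that touch pairwise and yet are hard to
hit are known as {\em brambles}, and the contrast between $\sqrt n$
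and $n$ in Example~\ref{ex:udisj} parallels the one that
\cite{GroheM09} found for brambles in expanders.
Proposition~\ref{prop:solid} is a standard pruning argument from the
theory of fault-tolerant networks \citep{AlonC88,Upfal94}.

Theorem~\ref{thm:lift} is a lifting theorem for nondeterministic
communication. \cite{GoosLMWZ16} proved such a theorem for all outer
functions, by approximating rectangles with nonnegative combinations
of conjunctions. Their gadget has logarithmically many bits and would
increase our dimension by a polynomial factor. \cite{Pabbaraju26}
obtains a covering bound with a constant-size gadget for a particular
family of unambiguous DNFs. The recursion behind
Proposition~\ref{prop:split}, which separates what two fibers have in
common from the rest, is a weighted relative of Pajor's
(\citeyear{Pajor85}) proof of the Sauer--Shelah lemma and of the
coordinate-by-coordinate argument of \cite{FranklR87}. The graph in
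Proposition~\ref{prop:polytope} is the conflict graph of
\cite{FeigeGLSS96}, followed by the usual degree reduction.

\paragraph{Open Problems}
We have not determined the best constant $c$ in
Theorem~\ref{thm:main}, and our argument is far too wasteful to
suggest its value. Our graphs are also built for the purpose. We do
not know whether the stable set polytope of a random cubic graph, or a
random $0/1$-polytope, has covering number $2^{\Omega(d)}$. There is
no semidefinite analogue to look for: \cite{LeeT12} showed that
arguments based on the support alone cannot give a bound larger than
$d+1$ on the size of a semidefinite lift.

\begin{thebibliography}{99}
\small
\bibitem[Alon and Chung(1988)]{AlonC88}
N.~Alon and F.~R.~K. Chung. Explicit construction of linear sized
tolerant networks. {\em Discrete Mathematics}, 72:15--19, 1988.

\bibitem[arXiv:2612.35578(2026)]{BoundedInd26}
arXiv:2612.35578. Exponential lower bounds for linear and semidefinite
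formulations and their approximations via bounded independence.
Preprint, 2026.

\bibitem[Chan et~al.(2016)]{ChanLRS16}
S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer. Approximate
constraint satisfaction requires large LP relaxations. {\em Journal of
the ACM}, 63(4), 2016.

\bibitem[de~Wolf(2003)]{deWolf03}
R.~de~Wolf. Nondeterministic quantum query and communication
complexities. {\em SIAM Journal on Computing}, 32:681--699, 2003.

\bibitem[Feige et~al.(1996)]{FeigeGLSS96}
U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy.
Interactive proofs and the hardness of approximating cliques. {\em
Journal of the ACM}, 43:268--292, 1996.

\bibitem[Fiorini et~al.(2013)]{FioriniKPT13}
S.~Fiorini, V.~Kaibel, K.~Pashkovich, and D.~O. Theis. Combinatorial
bounds on nonnegative rank and extended formulations. {\em Discrete
Mathematics}, 313:67--83, 2013.

\bibitem[Fiorini et~al.(2015)]{FioriniMPTW15}
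S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de~Wolf.
Exponential lower bounds for polytopes in combinatorial optimization.
{\em Journal of the ACM}, 62(2), 2015.

\bibitem[Frankl and R\"odl(1987)]{FranklR87}
P.~Frankl and V.~R\"odl. Forbidden intersections. {\em Transactions of
the American Mathematical Society}, 300:259--286, 1987.

\bibitem[Gabber and Galil(1981)]{GabberG81}
O.~Gabber and Z.~Galil. Explicit constructions of linear-sized
superconcentrators. {\em Journal of Computer and System Sciences},
22:407--420, 1981.

\bibitem[G\"o\"os et~al.(2016)]{GoosLMWZ16}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman.
Rectangles are nonnegative juntas. {\em SIAM Journal on Computing},
45:1835--1869, 2016.

\bibitem[G\"o\"os et~al.(2018)]{GoosJW18}
M.~G\"o\"os, R.~Jain, and T.~Watson. Extension complexity of
independent set polytopes. {\em SIAM Journal on Computing},
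47:241--269, 2018.

\bibitem[Grohe and Marx(2009)]{GroheM09}
M.~Grohe and D.~Marx. On tree width, bramble size, and expansion. {\em
Journal of Combinatorial Theory, Series B}, 99:218--228, 2009.

\bibitem[Hoory et~al.(2006)]{HooryLW06}
S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their
applications. {\em Bulletin of the American Mathematical Society},
43:439--561, 2006.

\bibitem[Kaibel and Weltge(2015)]{KaibelW15}
V.~Kaibel and S.~Weltge. A short proof that the extension complexity
of the correlation polytope grows exponentially. {\em Discrete \&
Computational Geometry}, 53:397--401, 2015.

\bibitem[Korman et~al.(2010)]{KormanKP10}
A.~Korman, S.~Kutten, and D.~Peleg. Proof labeling schemes. {\em
Distributed Computing}, 22:215--233, 2010.

\bibitem[Kothari and Lin(2026)]{KothariL26}
P.~K. Kothari and A.~D. Lin. Exponential lower bounds on semidefinite
programming relaxations for CSPs. arXiv:2612.02300, 2026.

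\bibitem[Kothari et~al.(2022)]{KothariMR22}
P.~K. Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles
by juntas and weakly exponential lower bounds for LP relaxations of
CSPs. {\em SIAM Journal on Computing}, 51(2), 2022.

\bibitem[Lee et~al.(2015)]{LeeRS15}
J.~R. Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of
semidefinite programming relaxations. In {\em Proceedings of STOC},
pages 567--576, 2015.

\bibitem[Lee and Theis(2012)]{LeeT12}
T.~Lee and D.~O. Theis. Support-based lower bounds for the positive
semidefinite rank of a nonnegative matrix. arXiv:1203.3961, 2012.

\bibitem[Margulis(1973)]{Margulis73}
G.~A. Margulis. Explicit constructions of concentrators. {\em Problemy
Peredachi Informatsii}, 9(4):71--80, 1973.

\bibitem[OpenAI(2026)]{OpenAI26}
OpenAI. Exponential PSD rank of positively shifted matching matrices.
Preprint, \texttt{github.com/openai/math}, October 2026.

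\bibitem[Pabbaraju(2026)]{Pabbaraju26}
C.~Pabbaraju. Optimal unambiguous DNFs and Alon--Saks--Seymour.
arXiv:2608.02533, 2026.

\bibitem[Pajor(1985)]{Pajor85}
A.~Pajor. {\em Sous-espaces $\ell_1^n$ des espaces de Banach}.
Hermann, Paris, 1985.

\bibitem[Raz and McKenzie(1999)]{RazM99}
R.~Raz and P.~McKenzie. Separation of the monotone NC hierarchy. {\em
Combinatorica}, 19:403--435, 1999.

\bibitem[Razborov(1992)]{Razborov92}
A.~A. Razborov. On the distributional complexity of disjointness. {\em
Theoretical Computer Science}, 106:385--390, 1992.

\bibitem[Rothvoss(2013)]{Rothvoss13}
T.~Rothvoss. Some 0/1 polytopes need exponential size extended
formulations. {\em Mathematical Programming}, 142:255--268, 2013.

\bibitem[Rothvoss(2017)]{Rothvoss17}
T.~Rothvoss. The matching polytope has exponential extension
complexity. {\em Journal of the ACM}, 64(6), 2017.

\bibitem[Upfal(1994)]{Upfal94}
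E.~Upfal. Tolerating a linear number of faults in networks of bounded
degree. {\em Information and Computation}, 115:312--320, 1994.

\bibitem[Yannakakis(1991)]{Yannakakis91}
M.~Yannakakis. Expressing combinatorial optimization problems by
linear programs. {\em Journal of Computer and System Sciences},
43:441--466, 1991.
\end{thebibliography}

\appendix
\section{Proofs}
\subsection{Details for Section~\ref{sec:notation}}
\paragraph{Proof of Proposition~\ref{prop:faces}}
Let $A_1\times B_1,\ldots,A_r\times B_r$ be a rectangle cover of the
non-incidence matrix of $P$, so that each $B_\ell$ is a set of
vertices. Put
$$
A'_\ell=\{x:Q_x\cap B_\ell=\emptyset\},\qquad
B'_\ell=\{y:v_y\in B_\ell\}.
$$
Each $A'_\ell\times B'_\ell$ is a rectangle of $M$. Suppose that
$M(x,y)\ne0$, so that $v_y\notin Q_x$. A proper face is the
intersection of the facets that contain it. Hence some facet $H$
contains $Q_x$ but not $v_y$, and $(H,v_y)\in A_\ell\times B_\ell$ for
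some $\ell$. No vertex in $B_\ell$ lies on $H$, and so none lies in
$Q_x$. Thus $(x,y)\in A'_\ell\times B'_\ell$, and $\rc(M)\le r$.
\hfill$\Box$

\medskip
The faces and vertices of a face $Q$ of $P$ are faces and vertices of
$P$. The proposition therefore also gives
\begin{equation}\label{eq:monotone}
  \rc(P)\ge\rc(Q)\quad\text{for every face $Q$ of $P$ of positive dimension.}
\end{equation}

\subsection{Details for Section~\ref{sec:leader}}
\paragraph{Proof of Proposition~\ref{prop:solid}}
{\em Part 1}. If $S$ is solid, then $W(S,S)\ge9|S|/10$. For nonempty
$S$, (\ref{eq:mixing}) now gives $|S|/N\ge9/10-1/20=17/20$.

{\em Part 2}. If $B$ is empty, take $S=[N]$. If $|B|\ge N/40$, take
$S=\emptyset$. Otherwise, start with $U=B$. As long as there is some
$v\notin U$ with $W(v,U)>1/10$, add one such $v$ to $U$. As $W$ is
symmetric and nonnegative, each addition increases $W(U,U)$ by more
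than $2/10$. If $|U|$ ever reached $2|B|$, we would at that moment
have
$$
W(U,U)>\frac{2|B|}{10}=\frac{|U|}{10}
\qquad\text{and}\qquad\frac{|U|}{N}<\frac1{20},
$$
contradicting (\ref{eq:mixing}). So the process ends with $|U|<2|B|$.
Let $S=[N]\setminus U$. This set is disjoint from $B$, and every
$v\in S$ has $W(v,S)=1-W(v,U)\ge9/10$. \hfill$\Box$

\paragraph{Proof of Proposition~\ref{prop:selector}}
{\em Part 1}. Suppose that two rows $i\ne i'$ of $a$ are nonzero. By
(R1) and Proposition~\ref{prop:solid}, each has at least $17N/20$
ones. So there are at least $14N/20$ columns $s$ with
$a(i,s)=a(i',s)=1$. Only $N/2$ columns satisfy
$\langle i,s\rangle=\langle i',s\rangle$, so we can choose such an $s$
with $\langle i,s\rangle\ne\langle i',s\rangle$. By (R4), column $s$
is nonzero both in $b_0$ and in $b_1$. By (R2) and
Proposition~\ref{prop:solid}, it has at least $17N/20$ ones in each of
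them. Hence (R3) fails at some cell of that column, a contradiction.

{\em Part 2}. We apply Part 2 of Proposition~\ref{prop:solid} first to
the columns and then to the rows. For each $s$, choose a solid set
$S_s$ that is disjoint from $\{i:(i,s)\in L\}$, in such a way that
$$
\sum_s(N-|S_s|)\le40|L|.
$$
Next, for each $i$, choose a solid set $R_i$ that is disjoint from
$\{s:i\notin S_s\}$, in such a way that
$$
\sum_i(N-|R_i|)\le40\sum_i|\{s:i\notin S_s\}|
=40\sum_s(N-|S_s|)\le1600|L|.
$$
Let $\bar L=\{(i,s):s\notin R_i\}$, so that $|\bar L|\le1600|L|$. By
construction, for all $i$ and $s$,
\begin{equation}\label{eq:chain}
  s\in R_i\ \Longrightarrow\ i\in S_s\ \Longrightarrow\ (i,s)\notin L.
\end{equation}
Now fix $(i,j)\notin\bar L$, and define a selector by
\begin{align*}
  a(i',s)=1&\iff i'=i\text{ and }s\in R_i,\\
  b_u(i',s)=1&\iff u=\langle i,s\rangle\text{ and }i'\in S_s.
\end{align*}
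Rules (R1) and (R2) hold because $R_i$, the sets $S_s$ and the empty
set are solid. Rule (R3) holds because each column is nonzero in at
most one of $b_0$ and $b_1$. Rule (R4) follows from the first
implication in (\ref{eq:chain}). The same display shows that all three
arrays vanish on $L$. Finally, $a(i,j)=1$ because $j\in R_i$.
\hfill$\Box$

\paragraph{Proof of Theorem~\ref{thm:function}}
{\em Locality}. Write $V(\sigma)$ as a sum of $N^2$ indicators, one
for each cell, and do the same for $V(\sigma')$. The rules at a cell
involve at most $D+1$ entries of each of the three arrays. Since $W$
is symmetric, each entry is involved in the rules of at most $D+1$
cells, one of which is its own. Each entry also occurs in at most one
product $a(i,j)a'(j,i)$. After absorbing the constant $1$ into one of
the terms, and merging any terms that have the same set of variables,
we obtain (\ref{eq:local}) with $k=3(D+1)$.

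{\em Values}. Clearly $F_N$ is integer-valued, $F_N\le2N^4+1$, and
$F_N(\zero)=1$. The sum of products in (\ref{eq:F}) is at most $N^2$,
so $F_N\ge1$ if either selector is illegal. If both are legal, then
$a$ and $a'$ each have at most one nonzero row, by
Proposition~\ref{prop:selector}. A product $a(i,j)a'(j,i)$ can be
nonzero only if $i$ is the nonzero row of $a$ and $j$ is the nonzero
row of $a'$. So the sum is at most $1$, and $F_N\ge0$.

{\em Hitting number}. Let $T$ be a set of fewer than $N^2/1600$
variables. Let $L$ be the set of cells at which at least one of the
three variables of $\sigma$ belongs to $T$, and define $L'$ in the
same way for $\sigma'$. Then $|L|+|L'|\le|T|$, so the sets provided by
Proposition~\ref{prop:selector} satisfy $|\bar L|+|\bar L'|<N^2$.
Hence there is a pair $(i,j)$ with $(i,j)\notin\bar L$ and
$(j,i)\notin\bar L'$. Choose a legal $\sigma$ that vanishes on $L$ and
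has $a(i,j)=1$, and a legal $\sigma'$ that vanishes on $L'$ and has
$a'(j,i)=1$. Then $z=(\sigma,\sigma')$ vanishes on $T$, and
$F_N(z)=0$. \hfill$\Box$

\subsection{Details for Section~\ref{sec:lift}}
\paragraph{Proof of Proposition~\ref{prop:split}}
We use induction on $n$, and write $c^\phi_T$ to show the dependence
on $\phi$. For $n=0$ the function $\phi$ is a number, and we take
$c^\phi_\emptyset=\phi$.

Let $n\ge1$. For $p\in[m]$, $u\in\{0,1\}$ and $w\in\Omega^{n-1}$,
define
\begin{align*}
  \phi^{p,u}(w)&=\Exp\bigl[\phi(w,Y_n)\mid Y_n(p)=u\bigr],\\
  \alpha^p(w)&=\min\{\phi^{p,0}(w),\phi^{p,1}(w)\},\\
  \beta^p(w)&=\phi^{p,0}(w)-\alpha^p(w).
\end{align*}
These are nonnegative functions on $\Omega^{n-1}$, so the induction
hypothesis applies to them. For $x=(x',p)$ and $T\subseteq[n-1]$, set
$$
c^\phi_T(x)=c^{\alpha^p}_T(x'),\qquad
c^\phi_{T\cup\{n\}}(x)=c^{\beta^p}_T(x').
$$
Since the tables are independent,
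\begin{equation}\label{eq:tower}
  \phi_{x}(z',u)=(\phi^{p,u})_{x'}(z')
  \quad\text{for all $z'\in\{0,1\}^{n-1}$ and $u\in\{0,1\}$.}
\end{equation}
Note also that the map $\psi\mapsto\psi_{x'}(z')$ is linear and
monotone.

{\em Proof of (\ref{eq:sum})}. By induction the left-hand side equals
$(\alpha^p)_{x'}(\zero)+(\beta^p)_{x'}(\zero)$. This is
$\phi_x(\zero)$, by (\ref{eq:tower}) and
$\alpha^p+\beta^p=\phi^{p,0}$.

{\em Proof of (\ref{eq:lower})}. Let $T\subseteq[n-1]$, and let $z'$
vanish on $T$. For both values of $u$ we have $\alpha^p\le\phi^{p,u}$,
and therefore
$$
c^\phi_T(x)\le(\alpha^p)_{x'}(z')\le\phi_x(z',u).
$$
Likewise, $\beta^p\le\phi^{p,0}$ gives
$c^\phi_{T\cup\{n\}}(x)\le(\beta^p)_{x'}(z')\le\phi_x(z',0)$.

{\em Proof of (\ref{eq:energy})}. Let $Y'$ be uniform on
$\Omega^{n-1}$. By induction the left-hand side is at most
$$
\frac1m\sum_{p=1}^m
\Exp\Bigl[\alpha^p(Y')^2+\frac m4\,\beta^p(Y')^2\Bigr].
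$$
We bound this separately for each value $w$ of $Y'$. Put
$$
\gamma_0=\Exp[\phi(w,Y_n)],\qquad
\gamma_p=\Exp\bigl[\phi(w,Y_n)(-1)^{Y_n(p)}\bigr]\quad(p\in[m]).
$$
Then $\phi^{p,0}(w)=\gamma_0+\gamma_p$ and
$\phi^{p,1}(w)=\gamma_0-\gamma_p$. It follows that
$0\le\alpha^p(w)\le\gamma_0$ and $0\le\beta^p(w)\le2|\gamma_p|$. Hence
$$
\frac1m\sum_{p=1}^m\Bigl(\alpha^p(w)^2+\frac m4\,\beta^p(w)^2\Bigr)
\le\gamma_0^2+\sum_{p=1}^m\gamma_p^2\le\Exp\bigl[\phi(w,Y_n)^2\bigr].
$$
The last step is Bessel's inequality for the orthonormal random
variables $1$ and $(-1)^{Y_n(p)}$, $p\in[m]$. Averaging over $w$
finishes the proof. \hfill$\Box$

\paragraph{Proof of Theorem~\ref{thm:lift}}
Let $\mu$ be the distribution on pairs $(x,y)$ under which $x$ is
uniform on $[m]^n$ and, given $x$, the tables $y$ are uniform subject
to $y[x]=\zero$. On the support of $\mu$ the matrix $M_{F,m}$ equals
$F(\zero)\ne0$, so every cover must contain that support. It therefore
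suffices to show that $\mu(A\times B)\le2^{-h/2}$ for every rectangle
$A\times B$ of $M_{F,m}$.

Apply Proposition~\ref{prop:split} to the indicator $\phi=\one_B$. Let
$x\in A$ and $|T|<h$. Since $\hit(F)\ge h$, some $z$ that vanishes on
$T$ has $F(z)=0$. The rectangle contains no zero entry, so no $y\in B$
has $y[x]=z$. Thus $\phi_x(z)=0$, and (\ref{eq:lower}) gives
$c_T(x)=0$.

Write $t=m/4$. We now use (\ref{eq:sum}), then the Cauchy--Schwarz
inequality, and then (\ref{eq:energy}) together with $\phi^2\le1$:
\begin{align*}
  \mu(A\times B)&=\Exp\bigl[\one_A(X)\,\phi_X(\zero)\bigr]
  \le\Exp\sum_{|T|\ge h}c_T(X)\\
  &\le\Bigl(\sum_{|T|\ge h}t^{-|T|}\Bigr)^{1/2}
  \Bigl(\Exp\sum_Tt^{|T|}c_T(X)^2\Bigr)^{1/2}
  \le\Bigl(\sum_{|T|\ge h}t^{-|T|}\Bigr)^{1/2}.
\end{align*}
Finally, $8n/t=32n/m\le h$, and so
$$
\sum_{|T|\ge h}t^{-|T|}\le\sum_{T\subseteq[n]}8^{|T|-h}\,t^{-|T|}
=8^{-h}(1+8/t)^n\le8^{-h}\exp(h)\le2^{-h}.
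\eqno\Box
$$

\paragraph{Proof of Proposition~\ref{prop:polytope}}
Let $\cE$ and $F_e$ be as in (\ref{eq:local}), and note that
$|\cE|\le kn$. Define a graph $G^\circ$ whose vertices are the pairs
$(e,w)$ with $e\in\cE$ and $w\in\Omega^e$. Two vertices $(e,w)$ and
$(e',w')$ are adjacent if $w_i\ne w'_i$ for some $i\in e\cap e'$.
There are at most $kn2^{mk}$ vertices, and each has degree between $1$
and $k^22^{mk}$.

{\em The rank}. For $y\in\Omega^n$, let $v_y$ be the indicator vector
of the stable set $\{(e,y_e):e\in\cE\}$. For $x\in[m]^n$, define a
linear functional on vectors $v$ indexed by the vertices of $G^\circ$:
$$
\ell_x(v)=\sum_{(e,w)}F_e\bigl((w_i(x_i))_{i\in e}\bigr)\,v(e,w).
$$
By (\ref{eq:local}), $\ell_x(v_y)=F(y[x])=M_{F,m}(x,y)$. So the rank
of $M_{F,m}$ is at most $kn2^{mk}\le Cn$.

{\em The faces}. For each $e$, the vertices $(e,w)$ form a clique.
Hence $\sum_wv(e,w)\le1$ is valid for $\stab(G^\circ)$. Let $Q$ be the
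face on which these inequalities are tight for all $e\in\cE$. A vertex
of $Q$ chooses one $w\in\Omega^e$ for each $e$, and any two of these
choices agree on their common indices. The vertices of $Q$ are
therefore exactly the vectors $v_y$. Since $F\ge0$, each $\ell_x$ is
nonnegative on $Q$. Consequently
$$
Q_x=\{v\in Q:\ell_x(v)=0\}
$$
is a face of $Q$, and hence of $\stab(G^\circ)$. We have $v_y\in Q_x$
if and only if $M_{F,m}(x,y)=0$, so Proposition~\ref{prop:faces} gives
$\rc(\stab(G^\circ))\ge\rc(M_{F,m})$.

{\em Degree three}. Replace each vertex $g$ of $G^\circ$, of degree
$r$ say, by a path
$$
g_1,\ \bar g_1,\ g_2,\ \ldots,\ \bar g_{r-1},\ g_r,
$$
and attach the $j$th edge at $g$ to $g_j$. The resulting graph $G$ has
maximum degree at most three and at most
$2k^22^{mk}\cdot kn2^{mk}=Cn$ vertices. Consider the face of
$\stab(G)$ on which the edge inequality $v(f)+v(f')\le1$ is tight for
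every path edge $\{f,f'\}$. On this face, all $g_j$ have a common
value, and all $\bar g_j$ have $1$ minus that value. A $0/1$-choice of
these common values gives a stable set of $G$ exactly when it is a
stable set of $G^\circ$. So the face is affinely isomorphic to
$\stab(G^\circ)$, and (\ref{eq:monotone}) yields
$\rc(\stab(G))\ge\rc(\stab(G^\circ))$. For fixed $k$ and $m$, both
graphs can be written down from $\cE$ in polynomial time.
\hfill$\Box$

\subsection{Details for Theorem~\ref{thm:main}}\label{app:main}
\paragraph{Proof of Theorem~\ref{thm:main}}
Fix the constants $k=3(D+1)$, $m=32\cdot9600$ and $C=2k^34^{mk}$.
Given $d\ge96C$, let $N$ be the largest power of $4$ with
$6CN^2\le d$. Then $N\ge4$ and $N^2>d/(96C)$. Put $n=6N^2$ and
$h=N^2/1600$, so that $m=32n/h$ and $Cn\le d$.

Let $M_d=M_{F_N,m}$. By Theorems~\ref{thm:function}
and~\ref{thm:lift},
$$
\rc(M_d)\ge2^{N^2/3200}\ge2^{cd},
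\qquad\text{where } c:=\frac1{3200\cdot96\,C}.
$$
This matrix has $m^n\le2^{mn}$ rows and $2^{mn}$ columns, and
$mn\le Cn\le d$. Its entries are integers between $0$ and
$2N^4+1\le d^2$, and its rank is at most $d$ by
Proposition~\ref{prop:polytope}. This proves Part 2.

The same proposition gives a graph $G$ of maximum degree at most
three, with at most $d$ vertices and $\rc(\stab(G))\ge2^{cd}$. It can
be computed in polynomial time, because the family $\cE$ for $F_N$ can
be read off from the explicit matrix $W$. Add isolated vertices to
obtain a graph $G_d$ with exactly $d$ vertices. The face of
$\stab(G_d)$ on which the new coordinates are zero is a copy of
$\stab(G)$, so Part 1 follows from (\ref{eq:monotone}). \hfill$\Box$

\end{document}
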